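\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bo}{\mathbf{0}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calX}{\mathcal{X}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

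\begin{document}

\title[Occupation time distribution of a quadrant]{Occupation time distribution of a quadrant\\ for planar Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bingham and Doney asked in 1988 for the law of the proportion of time that planar Brownian motion spends in a quadrant. We compute all its moments by a finite recursion, show that they are polynomials in $1/\pi$ with rational coefficients, and express the density as a convergent series with such coefficients. We then prove that no closed formula exists: the density is real analytic, but it cannot be built in finitely many steps from elementary functions, integrals and solutions of linear differential equations.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Consider a Brownian motion on the line, started at the origin. By a theorem of P.~L\'evy \cite{Levy}, the fraction of the time interval $[0,1]$ during which it is positive follows the \emph{arcsine law}, with density
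\begin{equation}\label{eq:as}
p_{\mathrm{as}}(y):=\frac{1}{\pi\sqrt{y(1-y)}}\,,\qquad 0<y<1.
\end{equation}
Now let $W_t=(W^1_t,W^2_t)$ be a planar Brownian motion with $W_0=\bo$, and put
\begin{equation}\label{eq:eta}
\eta:=\int_0^1\one_Q(W_t)\,\rmd t,\qquad Q:=(0,\infty)^2.
\end{equation}
The law of $\eta$ is not affected by a linear time change, so we normalize the generator of $W$ to be the Laplacian $\Delta$.

The problem of finding this law was posed by N.~H.~Bingham and R.~A.~Doney \cite{BD}, who calculated the first moments. J.~Desbois \cite{Desbois} corrected their third moment, obtained the fourth, and found the second and third moments for a general wedge. To our knowledge, no moment of $\eta$ beyond the fourth has been evaluated exactly. The power laws governing the tails of occupation times of cones were studied by T.~Meyre and W.~Werner \cite{MW}, R.~F.~Bass and K.~Burdzy \cite{BB}, and K.~Nakayama \cite{Nak}. P.~Ernst and L.~Shepp \cite{ES} treated the variant with two opposite quadrants by the Kontorovich--Lebedev transform. They arrived at an equation which they could not solve, and suggested that an explicit solution might be impossible. Moment bounds for that variant are due to C.~Profeta \cite{Prof}.

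Following L.~Bogachev and N.~Ratanov \cite{BR}, we use the Feynman--Kac formula and the Laplace transform. Our approach resembles their work on the telegraph process, which proceeds in two steps. First, for the Heaviside function $H=\one_{(0,\infty)}$, the Laplace-transformed Feynman--Kac equation is solved on each half-line and the two solutions are matched at the origin. Second, a general functional is compared with the Heaviside one by means of an integral equation. The quadrant fits into this scheme because, off the coordinate axes,
\begin{equation}\label{eq:key}
1-\one_Q(\bx)=H(-x_1)+H(-x_2)-\one_D(\bx),\qquad D:=(-\infty,0]^2.
\end{equation}
The first two terms on the right give independent Heaviside problems. The last term is a perturbation, which turns out to have relative size at most $\frac12$.

The aim of this paper is to answer the question of Bingham and Doney in two ways. We determine the law of $\eta$ through a finite recursion for each moment and a convergent series for the density. We also prove that the density has no closed form, in the broad sense defined in Section~\ref{sec:results}. The obstruction lies at the endpoint $y=1$, where the expansion of the density involves infinitely many different scales in $\log(1-y)$.

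\begin{remark}
Two further ingredients have precedents. Treating a right-angled corner as a perturbation of a separable potential is a known device in the theory of dielectric waveguides \cite{KTG}. Excluding closed forms by controlling invariant hypersurfaces is the strategy of K.~Nishioka \cite{Nish} and H.~Umemura \cite{Ume} for the first Painlev\'e equation; see \cite{KS} for related structure theorems. Here it is applied without knowing any differential equation for the function in question.
\end{remark}

Section~\ref{sec:results} contains the statements, and Section~\ref{sec:FK} develops the Feynman--Kac comparison. The four theorems are proved in Sections~\ref{sec:th1}--\ref{sec:th4}, one in each. Section~\ref{sec:concl} lists some questions that remain open.

\section{Statement of the main results}\label{sec:results}

Let $\calR$ be the ring of functions of $\theta$ generated over $\QQ$ by $1/\pi$, $\theta/\pi$, $(\sin\theta)^{\pm1}$ and $(\cos\theta)^{\pm1}$. Any $A\in\calR$ is uniquely a finite sum $\sum_k (\theta/2\pi)^k\,r_k(\theta)$ with $2\pi$-periodic $r_k\in\calR$. Using the Bernoulli polynomials $\mathsf B_k$, set
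\begin{equation}\label{eq:sharp}
A^\sharp(\theta):=\sum_k \frac{\mathsf B_{k+1}(\theta/2\pi)}{k+1}\,r_k(\theta),
\qquad\text{so that}\quad A^\sharp(\theta+2\pi)-A^\sharp(\theta)=A(\theta).
\end{equation}
For $p,q\in(0,1)$, start from
\begin{equation}\label{eq:F1}
F_1(p,q):=\frac{1}{1-p^2-q^2}\left(\frac14-\frac{q\arccos p}{2\pi\sqrt{1-p^2}}-\frac{p\arccos q}{2\pi\sqrt{1-q^2}}\right)
\end{equation}
and define successively, for $n\ge1$,
\begin{gather}
A_n(\theta):=F_n(\sin\theta,\cos\theta),\qquad
\Phi_n(p,q):=\frac12\sum_{0<\theta\le2\pi}\Res_{\theta}\,\frac{q+\cos\theta}{p-\sin\theta}\,A_n^\sharp(\theta),\label{eq:Phi}\\
F_{n+1}(p,q):=\frac{F_n(p,q)-\Phi_n(p,q)-\Phi_n(q,p)}{1-p^2-q^2}\,.\label{eq:rec}
\end{gather}
The sum in \eqref{eq:Phi} has at most six terms. They come from the points $\arcsin p$, $\pi-\arcsin p$ and $j\pi/2$ ($1\le j\le4$).

\begin{theorem}\label{th1}
The recursion is well defined: for each $n\ge1$, the singularity of $F_n$ on the circle $p^2+q^2=1$ is removable, and $A_n\in\calR$. The moments of $\eta$ are
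\[
m_n:=\EE\,\eta^n=F_n(0+,0+).
\]
Each $m_n$ is a polynomial in $1/\pi$ with rational coefficients, of degree at most $n$.
\end{theorem}

\begin{remark}
The first step gives
\[
A_1(\theta)=\frac1{4\pi}\left(\frac{\theta}{\sin^2\theta}+\frac{\pi/2-\theta}{\cos^2\theta}-\frac1{\sin\theta\cos\theta}\right),\qquad
\Phi_1(0+,0+)=\frac3{64}+\frac1{16\pi^2}\,.
\]
Hence $m_1=\frac14$ and $m_2=\frac5{32}-\frac1{8\pi^2}$, the known values.
\end{remark}

Denote by $\mathsf T_n$ and $\mathsf U_n$ the Chebyshev polynomials of the first and second kind, and let
\begin{equation}\label{eq:cn}
c_n:=\EE\,\mathsf T_n(1-2\eta)=1+\sum_{k=1}^n(-4)^k\,\frac{n}{n+k}\binom{n+k}{2k}m_k\in\QQ[1/\pi].
\end{equation}
For example, $c_1=\frac12$ and $c_2=\frac14-\frac1{\pi^2}$.

\begin{theorem}\label{th2}
The random variable $\eta$ has a density $f$, which is real analytic on $(0,1)$ and is given by
\begin{equation}\label{eq:density}
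f(y)=p_{\mathrm{as}}(y)\left(1+2\sum_{n=1}^\infty c_n\mathsf T_n(1-2y)\right).
\end{equation}
The series converges uniformly on compact subsets of $(0,1)$.
\end{theorem}

The next result describes the density at the right endpoint.

\begin{theorem}\label{th3}
There is a function $\Xi$, holomorphic near the origin of $\CC^2$, such that
\[
f(1-\eps)=\Xi(\eps,\eps^2\log\eps)
\]
for all small $\eps>0$. Moreover,
\[
\Xi(0,X)=\frac{h_0}{\pi}\left(1+\frac{\gamma_0X}{8\pi}\right)^{-2},
\]
where $h_0\in(1,2]$ and $\gamma_0>0$ are given by the series \eqref{eq:h0}. In particular, $f(1-)=h_0/\pi$.
\end{theorem}

We say that an analytic function has a \emph{closed form} if, on some disc, it belongs to the last member of a chain of fields of meromorphic functions
\begin{equation}\label{eq:tower}
\CC(y)=E_0\subset E_1\subset\dots\subset E_m,
\end{equation}
where $E_k$ is generated over $E_{k-1}$ by the entries of an invertible matrix $Y_k$ such that $Y_k'Y_k^{-1}$ has entries in $E_{k-1}$. Thus each step adjoins the solutions of a linear differential equation whose coefficients have already been constructed.

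This class is stable under arithmetic operations, differentiation, indefinite integration, composition and the solution of algebraic equations. It contains all elementary and Liouvillian functions, all generalized hypergeometric, Bessel and Heun functions, elliptic integrals and polylogarithms.

\begin{theorem}\label{th4}
The density $f$ does not have a closed form on any subinterval of $(0,1)$.
\end{theorem}

\begin{remark}
The same is then true of the distribution function of $\eta$. A special case of Theorem~\ref{th4} is that $f$ satisfies no linear differential equation with polynomial coefficients. By contrast, the arcsine density \eqref{eq:as} is algebraic, and the density found in \cite{BR} for the telegraph process is a polynomial in exponentials and Bessel functions.
\end{remark}

\section{The Feynman--Kac formula and the Heaviside comparison}\label{sec:FK}

We work with the Stieltjes transform
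\[
w(z):=\EE\,\frac1{z+1-\eta}\,,\qquad z\in\CC\setminus[-1,0].
\]
For $z>0$, Brownian scaling gives $w(z)=u_z(\bo)$, where
\[
u_z(\bx):=\EE_{\bx}\int_0^\infty\exp\left\{-zt-\int_0^t\bigl(1-\one_Q(W_s)\bigr)\rmd s\right\}\rmd t .
\]

Let $\calX$ be the Banach space of bounded continuous functions on $D$. Let $\calK$ be the Banach space of kernels $k(\bx,\bx')$ on $D\times D$ for which $\bx\mapsto k(\bx,\cdot)\in L^1(D)$ is bounded and continuous. Such a kernel acts on $\calX$, with operator norm $\sup_{\bx}\|k(\bx,\cdot)\|_1$. We write $\langle\phi,\psi\rangle:=\int_D\phi\psi$, and $\phi\otimes\phi$ for the kernel $\phi(\bx)\phi(\bx')$.

Let $P_t(x,x')$ be the transition density of $W^1$ killed at rate $H(-x)$, and let $P_t1(x)$ be its total mass. For $\bx,\bx'\in D$ define
\begin{equation}\label{eq:Sv}
S(z)(\bx,\bx'):=\int_0^\infty\rme^{-zt}P_t(x_1,x_1')P_t(x_2,x_2')\,\rmd t,\qquad
v(z)(\bx):=\int_0^\infty\rme^{-zt}P_t1(x_1)P_t1(x_2)\,\rmd t .
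\end{equation}

\begin{lemma}\label{lm:comp}
For $z\ge0$ we have $\|S(z)\|\le\frac12$, and for $z>0$
\begin{equation}\label{eq:w}
w(z)=\bigl[(I-S(z))^{-1}v(z)\bigr](\bo).
\end{equation}
\end{lemma}

\begin{proof}
Put $C_t:=\int_0^t\one_D(W_s)\,\rmd s$. The killing rate $H(-x_1)+H(-x_2)$ equals $2$ inside $D$. Hence $\|S(z)(\bx,\cdot)\|_1\le\EE_{\bx}\int_0^\infty\rme^{-2C_t}\,\rmd C_t\le\frac12$. Next, insert \eqref{eq:key} into the definition of $u_z$, and write $\rme^{C_t}=1+\int_0^t\rme^{C_t-C_s}\,\rmd C_s$. The Markov property at time $s$ gives $u_z=v(z)+S(z)u_z$ on $D$. Since $u_z$ is bounded, \eqref{eq:w} follows.
\end{proof}

The kernel $S_0:=S(0)$ is nonnegative and symmetric, so it also has norm at most $\frac12$ on $L^1(D)$ and $L^2(D)$. It commutes with the exchange of $x_1$ and $x_2$.

Now we solve the Heaviside problem. Let $p_t^\circ$ be the heat kernel of $(-\infty,0)$ with absorption at zero.

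\begin{lemma}\label{lm:1d}
Fix $\ell\in(0,1)$. For $t>0$ and $x,x'\le0$,
\begin{align}
P_t(x,x')&=\rme^{-t}p_t^\circ(x,x')+\frac1\pi\int_0^\ell\rme^{-\lambda t}\sqrt\lambda\;\rme^{(x+x')\sqrt{1-\lambda}}\,\rmd\lambda+\rho_t(x,x'),\label{eq:P}\\
P_t1(x)&=\frac1\pi\int_0^\ell\frac{\rme^{-\lambda t}\,\rme^{x\sqrt{1-\lambda}}}{\sqrt{\lambda(1-\lambda)}}\,\rmd\lambda+O(\rme^{-\ell t}),\label{eq:P1}
\end{align}
uniformly in $x$, where $\int_{-\infty}^0|\rho_t(x,x')|\,\rmd x'\le C\rme^{cx-\ell t}$ for some constants $C,c>0$.
\end{lemma}

\begin{proof}
Set $\kappa:=\sqrt z$ and $\tilde\kappa:=\sqrt{z+1}$. The Laplace transforms of $P_t(\cdot,x')$ and $P_t1$ are the bounded solutions of $(z+H(-x))u-u''=\delta_{x'}$ and $(z+H(-x))u-u''=1$. Solving on each half-line and matching the values and derivatives at zero, we find that for $x\le0$ they equal
\[
\frac{\rme^{-\tilde\kappa|x-x'|}-\rme^{\tilde\kappa(x+x')}}{2\tilde\kappa}+(\tilde\kappa-\kappa)\,\rme^{\tilde\kappa(x+x')}
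\qquad\text{and}\qquad
\frac{1-\rme^{\tilde\kappa x}}{\tilde\kappa^2}+\frac{\rme^{\tilde\kappa x}}{\kappa\tilde\kappa}\,.
\]
The first terms are the transforms of $\rme^{-t}p_t^\circ$ and of its total mass.

To invert the second terms, deform the Bromwich contour into the two sides of the cut $[-\ell,0]$ and the rays $-\ell+\rme^{\pm3\pi\rmi/4}\RR_+$. The cut gives the integrals in \eqref{eq:P} and \eqref{eq:P1}. On the rays, $\Re\tilde\kappa\ge c>0$, while $\tilde\kappa-\kappa$ and $1/(\kappa\tilde\kappa)$ are bounded. This proves the estimates for $t\ge1$. For $t\le1$, it is enough to note that $P_t-\rme^{-t}p_t^\circ$ is nonnegative, with mass at most $\PP_x\{W^1\text{ hits }0\text{ by time }1\}\le C\rme^{x}$.
\end{proof}

For $z$ in the half-plane $\Pi:=\{\Re z>-1\}$ and $\xi\in[-1,1]$, put
\begin{gather}
\psi_{z,\xi}(\bx):=\exp\Bigl\{x_1\sqrt{1+z(1+\xi)/2}+x_2\sqrt{1+z(1-\xi)/2}\Bigr\},\notag\\
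N(z):=\frac1{4\pi^2}\int_{-1}^1\psi_{z,\xi}\otimes\psi_{z,\xi}\,\sqrt{1-\xi^2}\,\rmd\xi,\qquad
b(z):=\frac1{\pi^2}\int_{-1}^1\frac{\psi_{z,\xi}}{\sqrt{1+z+z^2(1-\xi^2)/4}}\,\frac{\rmd\xi}{\sqrt{1-\xi^2}}\,.\label{eq:Nb}
\end{gather}
The functions $N$ and $b$ are holomorphic in $\Pi$. With $\psi_0(\bx):=\rme^{x_1+x_2}$, we have $N(0)=\psi_0\otimes\psi_0/(8\pi)$ and $b(0)=\psi_0/\pi$.

\begin{lemma}\label{lm:log}
There are holomorphic functions $M:\Pi\to\calK$ and $a:\Pi\to\calX$, with $M(0)=S_0$, such that for $z>0$
\begin{equation}\label{eq:log}
S(z)=M(z)-z^2\log z\,N(z),\qquad v(z)=a(z)-\log z\;b(z).
\end{equation}
For every $z\in\Pi\setminus\{0\}$ and every branch of the logarithm, the operator $S(z)$ defined by \eqref{eq:log} is the sum of a compact operator and an operator of norm less than $1$.
\end{lemma}

\begin{proof}
Insert \eqref{eq:P} twice into \eqref{eq:Sv}. Every product except that of the two $\lambda$-integrals has norm $O(\rme^{-\ell t})$, so its Laplace transform is holomorphic for $\Re z>-\ell$. The remaining product contributes
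\[
\frac1{\pi^2}\int_0^\ell\!\!\int_0^\ell\frac{\sqrt{\lambda_1\lambda_2}}{z+\lambda_1+\lambda_2}\,
\rme^{(x_1+x_1')\sqrt{1-\lambda_1}+(x_2+x_2')\sqrt{1-\lambda_2}}\,\rmd\lambda_1\,\rmd\lambda_2 .
\]
The region $\lambda_1+\lambda_2>\ell$ again gives a holomorphic function. In the remaining triangle, the substitution $\lambda_{1,2}=\eps(1\pm\xi)/2$ yields $\int_0^\ell g(-\eps)(z+\eps)^{-1}\rmd\eps$ with $g(z)=z^2N(z)$. Now
\[
\int_0^\ell\frac{g(-\eps)}{z+\eps}\,\rmd\eps=\int_0^\ell\frac{g(-\eps)-g(z)}{z+\eps}\,\rmd\eps+g(z)\log(z+\ell)-g(z)\log z,
\]
and the first two terms on the right are holomorphic for $\Re z>-\ell$. Since $\ell<1$ is arbitrary, the first formula in \eqref{eq:log} follows, and $z\downarrow0$ gives $M(0)=S_0$. The same calculation with \eqref{eq:P1} and $g=b$ proves the second formula.

For the last claim, consider the part of $S(z)$ in which $P_t(x_1,x_1')$ is replaced by $\rme^{-t}p_t^\circ(x_1,x_1')$. Put $s:=1+\Re z>0$, and let $\tau_t\le t$ be the time spent by $W^2$ below zero up to time $t$. The norm of this part is at most
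\[
\sup_{x_2}\,\EE_{x_2}\int_0^\infty\rme^{-st-\tau_t}\,\rmd\tau_t\le\frac1{1+s}\,.
\]
In the calculation above, all other terms carry a factor $\rme^{cx_1}$. Consequently $\|S(z)(\bx,\cdot)\|_1\le(1+s)^{-1}+O(\rme^{cx_1})$. By symmetry, the same bound holds with $x_2$ in place of $x_1$. So we may choose a continuous, compactly supported cutoff $\chi(\bx)$ such that $\|(1-\chi)S(z)\|<1$. The operator $\chi S(z)$ is compact by the Arzel\`a--Ascoli theorem.
\end{proof}

\section{Proof of Theorem \ref{th1}}\label{sec:th1}

The kernel of $(1-\Delta)^{-1}$ is $g_0(\bx):=K_0(|\bx|)/(2\pi)$, where $K_0$ is the Macdonald function. Set $g_n:=g_0*(\one_Qg_{n-1})$. In this section we \emph{define}
\begin{equation}\label{eq:Fn}
F_n(p,q):=\int_Q\rme^{-px_1-qx_2}\,g_{n-1}(\bx)\,\rmd\bx,\qquad \Re p,\ \Re q\ge0,
\end{equation}
and show that these functions satisfy \eqref{eq:F1}--\eqref{eq:rec}. They are symmetric, continuous, and holomorphic for $\Re p,\Re q>0$. Thus $A_n(\theta)=F_n(\sin\theta,\cos\theta)$ is holomorphic in the strip $0<\Re\theta<\pi/2$. It tends to zero along vertical lines there, by dominated convergence.

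Let $\zeta$ be an independent exponential time with mean $1$. By the Markov property, the $n$th moment of $\int_0^\zeta\one_Q(W_t)\,\rmd t$ equals $n!\,F_n(0,0)$. By scaling, it also equals $n!\,m_n$. Hence $m_n=F_n(0,0)$.

The normal derivative of $g_0$ vanishes on $\partial Q\setminus\{\bo\}$, and $Q$ receives one quarter of the point source. Green's formula therefore gives
\[
(1-p^2-q^2)F_1(p,q)=\tfrac14-q\,\hat g(p)-p\,\hat g(q),\qquad
\hat g(p):=\frac1{2\pi}\int_0^\infty\rme^{-px}K_0(x)\,\rmd x=\frac{\arccos p}{2\pi\sqrt{1-p^2}}\,,
\]
which is \eqref{eq:F1}. Below, $\int_{(c)}$ denotes upward integration along the line $\Re\theta=c$.

\begin{lemma}\label{lm:rec}
For $0<p,q<1/\sqrt2$, with $\omega_p:=\sqrt{1-p^2}$,
\begin{equation}\label{eq:rec0}
F_{n+1}(p,q)=\frac{F_n(p,q)}{1-p^2-q^2}-\frac{F_n(p,\omega_p)}{2\omega_p(\omega_p-q)}-\frac{F_n(\omega_q,q)}{2\omega_q(\omega_q-p)}
+\frac1{4\pi\rmi}\int_{(\pi/4)}\frac{A_n(\theta)\,\rmd\theta}{(\sin\theta-p)(\cos\theta-q)}\,.
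\end{equation}
\end{lemma}

\begin{proof}
Write $e(\bx):=\rme^{-px_1-qx_2}$, so that $F_{n+1}(p,q)=\int_Qg_{n-1}\cdot g_0*(\one_Qe)$. Split $\one_Q$ into four terms according to \eqref{eq:key}. We have $g_0*e=e/(1-p^2-q^2)$, and for $\bx\in Q$
\[
g_0*\bigl(H(-x_2)\,e\bigr)(\bx)=\rme^{-px_1}\int_{-\infty}^0\frac{\rme^{-\omega_p(x_2-x')}}{2\omega_p}\,\rme^{-qx'}\,\rmd x'=\frac{\rme^{-px_1-\omega_px_2}}{2\omega_p(\omega_p-q)}\,.
\]
The term with $H(-x_1)$ is symmetric to this one. Finally, shifting the contour in $K_0(r)=\frac12\int_\RR\rme^{-r\cosh t}\,\rmd t$ gives
\[
g_0(\bx)=\frac1{4\pi\rmi}\int_{(\pi/4)}\rme^{-x_1\sin\theta-x_2\cos\theta}\,\rmd\theta,\qquad\bx\in Q.
\]
On this line $\Re\sin\theta=\Re\cos\theta\ge1/\sqrt2$. By Fubini's theorem,
\[
g_0*(\one_De)(\bx)=\frac1{4\pi\rmi}\int_{(\pi/4)}\frac{\rme^{-x_1\sin\theta-x_2\cos\theta}}{(\sin\theta-p)(\cos\theta-q)}\,\rmd\theta,\qquad\bx\in Q.
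\]
Integrating the four terms against $g_{n-1}$ over $Q$ proves \eqref{eq:rec0}.
\end{proof}

Let $\calR_n\subset\calR$ be the $\QQ$-span of the monomials of total degree at most $n$ in $1/\pi$ and $\theta/\pi$. This space is stable under differentiation. The Laurent coefficients of its elements at the points $j\pi/2$ are rational polynomials in $1/\pi$ of degree at most $n$. We prove the following statement by induction.

\smallskip
$(\mathrm H_n)$\quad For $p=\sin\alpha_1$ and $q=\sin\alpha_2$, with $\alpha_1,\alpha_2\in(0,\pi/2)$, the function $(1-p^2-q^2)^nF_n(p,q)$ is a finite sum of products $r(\alpha_1)\,\tilde r(\alpha_2)$ with $r\in\calR_k$, $\tilde r\in\calR_{n-k}$, $0\le k\le n$.
\smallskip

For $n=1$ this is clear from \eqref{eq:F1}. Assume $(\mathrm H_n)$. Apply $\partial_q=(\cos\alpha_2)^{-1}\partial_{\alpha_2}$ to the function in $(\mathrm H_n)$ $n$ times, and put $\alpha_1=\theta$, $\alpha_2=\pi/2-\theta$. The result is $n!\,(-2\cos\theta)^nA_n(\theta)$. Hence $A_n\in\calR_n$ and $A_n^\sharp\in\calR_{n+1}$.

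The periodic coefficients $r_k$ of $A_n$ are rational functions of $\rme^{\rmi\theta}$. Since $A_n$ tends to zero along a vertical line, each $r_k$ must decay exponentially as $\Im\theta\to\pm\infty$. So do $A_n$ and $A_n^\sharp$, uniformly in vertical strips.

Multiply \eqref{eq:rec0} by $1-p^2-q^2$, and use the symmetry $A_n(\pi/2-\theta)=A_n(\theta)$ together with
\[
\frac{1-p^2-q^2}{(\sin\theta-p)(\cos\theta-q)}=\frac{q+\cos\theta}{\sin\theta-p}+\frac{p+\sin\theta}{\cos\theta-q}\,.
\]
We obtain \eqref{eq:rec} with $\Phi_n(\sin\alpha,q)$, $0<\alpha<\pi/4$, replaced by
\[
\frac{q+\cos\alpha}{2\cos\alpha}\,A_n(\alpha)+\frac1{4\pi\rmi}\int_{(\pi/4)}\frac{q+\cos\theta}{\sin\alpha-\sin\theta}\,A_n(\theta)\,\rmd\theta
=\frac1{4\pi\rmi}\int_{(c)}\frac{q+\cos\theta}{\sin\alpha-\sin\theta}\,A_n(\theta)\,\rmd\theta,
\]
where $0<c<\alpha$. By \eqref{eq:sharp}, the last integral equals $\int_{(c+2\pi)}-\int_{(c)}$ of the same kernel times $A_n^\sharp$. The residue theorem turns this into \eqref{eq:Phi}. So \eqref{eq:rec} holds for small $p,q$, and then for all $p,q\in(0,1)$ by analytic continuation.

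The residues at $\alpha$ and $\pi-\alpha$ belong to $\calR_{n+1}+q\calR_{n+1}$ as functions of $\alpha$. So do those at the points $j\pi/2$, whose denominators are powers of $\sin\alpha$ and $1\pm\sin\alpha$; note that $(1\pm\sin\alpha)^{-1}=(1\mp\sin\alpha)/\cos^2\alpha$. This proves $(\mathrm H_{n+1})$.

Finally, $m_n$ is the constant term of the Laurent series of $F_n(\sin\alpha,\sin\alpha)$ at $\alpha=0$. By $(\mathrm H_n)$, it is a rational polynomial in $1/\pi$ of degree at most $n$. This completes the proof of Theorem~\ref{th1}.

\section{Proof of Theorem \ref{th2}}\label{sec:th2}

\begin{lemma}\label{lm:atoms}
The law of $\eta$ has no atoms.
\end{lemma}

\begin{proof}
The process $W$ enters every open wedge at the origin immediately, so $0<\eta<1$ almost surely. Write $W_t=\widetilde W_t+tZ\,(1,1)$, where the Gaussian variable $Z:=(W_1^1+W_1^2)/2$ is independent of $\widetilde W$. Then $\eta$ is the Lebesgue measure of $\{t\in(0,1]:G_t<Z\}$, where $G_t:=-t^{-1}\min(\widetilde W_t^1,\widetilde W_t^2)$ is continuous. As a function of $Z$, this measure is strictly increasing wherever it lies in $(0,1)$. Hence, given $\widetilde W$ and $y\in(0,1)$, at most one value of $Z$ gives $\eta=y$.
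\end{proof}

By Lemma~\ref{lm:log}, $I-S(z)$ is a holomorphic family of Fredholm operators on the domain $\Pi\setminus\rmi(-\infty,0]$. It is invertible for $z>0$. By the analytic Fredholm theorem \cite[\S XI.8]{GGK}, its inverse is meromorphic on that domain. Formula \eqref{eq:w} now continues $w$ meromorphically from the upper half-plane across $(-1,0)$.

There is no pole on this interval, because for $0<\eps<1$
\[
\lim_{\delta\downarrow0}\,\rmi\delta\,w(-\eps+\rmi\delta)=\PP\{\eta=1-\eps\}=0 .
\]
By the Stieltjes inversion formula and Lemma~\ref{lm:atoms}, $\eta$ has the real analytic density
\begin{equation}\label{eq:inv}
f(1-\eps)=-\frac1\pi\Im w(-\eps+\rmi0)=\frac{w(-\eps-\rmi0)-w(-\eps+\rmi0)}{2\pi\rmi}\,.
\end{equation}

The random angle $\arccos(1-2\eta)$ has density $f(y)\sqrt{y(1-y)}$ at the point $\vartheta=\arccos(1-2y)$. This density is integrable and smooth on $(0,\pi)$, and its cosine series is $\pi^{-1}(1+2\sum_{n\ge1} c_n\cos n\vartheta)$. By Riemann's localization principle, the series converges to the density uniformly on compact subsets of $(0,\pi)$. This is \eqref{eq:density}, and Theorem~\ref{th2} is proved.

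\section{Proof of Theorem \ref{th3}}\label{sec:th3}

Treat the logarithm in \eqref{eq:log} as an independent variable $L$, and put
\begin{equation}\label{eq:R}
R(z,L):=\Bigl[\bigl(I-M(z)+z^2L\,N(z)\bigr)^{-1}\bigl(a(z)-L\,b(z)\bigr)\Bigr](\bo).
\end{equation}
Since $\|M(0)\|\le\frac12$, we have $R(z,L)=R_0(z,z^2L)-L\,R_1(z,z^2L)$, where $R_0(z,X)$ and $R_1(z,X)$ are holomorphic near $(0,0)$. Moreover, $w(z)=R(z,\log z)$ for small $z$ off the cut. Thus \eqref{eq:inv} becomes
\begin{equation}\label{eq:fR}
f(1-\eps)=\frac{R(-\eps,\log\eps-\rmi\pi)-R(-\eps,\log\eps+\rmi\pi)}{2\pi\rmi}
=-\frac1{2\pi}\int_{-\pi}^\pi\partial_LR(-\eps,\log\eps+\rmi s)\,\rmd s .
\end{equation}
With $X=z^2L$, we have $-\partial_LR=\partial_X(XR_1)-z^2\partial_XR_0$, which is holomorphic in $(z,X)$. This gives the required function $\Xi$, and $\Xi(0,X)=\partial_X\bigl(XR_1(0,X)\bigr)$.

Set $G_0:=(I-S_0)^{-1}$ and
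\begin{equation}\label{eq:h0}
h_0:=(G_0\psi_0)(\bo)=\sum_{n=0}^\infty(S_0^n\psi_0)(\bo),\qquad
\gamma_0:=\langle\psi_0,G_0\psi_0\rangle=\sum_{n=0}^\infty\langle\psi_0,S_0^n\psi_0\rangle .
\end{equation}
All terms are positive and $\|S_0\|\le\frac12$, so $1<h_0\le2$ and $\gamma_0>0$. Inverting a rank-one perturbation, we get
\[
R_1(0,X)=\frac1\pi\Bigl[\Bigl(I-S_0+\frac X{8\pi}\,\psi_0\otimes\psi_0\Bigr)^{-1}\psi_0\Bigr](\bo)=\frac{h_0}{\pi\,(1+\gamma_0X/(8\pi))}\,,
\]
and the formula for $\Xi(0,X)$ follows. Theorem~\ref{th3} is proved.

\section{Proof of Theorem \ref{th4}}\label{sec:th4}

We shall place the expansion of $f$ at $y=1$ in a field $\calM$ of formal meromorphic functions of $L$. We then show that it is not rational in $L$, whereas every element of $\calM$ having a closed form is rational in $L$.

Let $\Bbbk:=\CC((z))$, with its valuation $\ord$. Let $\calO$ be the ring of entire functions of $L$ over $\Bbbk$,
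\[
\calO:=\Bigl\{g=\sum_{n\ge0}g_nL^n:\ g_n\in\Bbbk,\ \ n^{-1}\ord g_n\to+\infty\Bigr\}\subset\CC[L]((z)).
\]
Denote by $\calM$ its field of fractions, and put $K:=\Bbbk(L)\subset\calM$. These fields carry the derivation
\[
\partial:=z\,\partial_z+\partial_L,
\]
which represents $z\,\rmd/\rmd z$ when $L=\log z$. Their constants are $\CC$, as is seen by comparing coefficients in $\CC(L)((z))$. For each $r>0$, the formula $\nu_r(g):=\min_n(\ord g_n-rn)$ defines a valuation on $\calO$, and $\nu_r(\partial g)\ge\nu_r(g)$.

We use the factorization theorem for non-archimedean entire functions (see \cite{Laz}). Every nonzero element of $\calO$ is, up to a constant, a unique convergent product of irreducible polynomials over $\Bbbk$, and divisibility is determined by the multiplicities of these factors. In particular, greatest common divisors exist in $\calO$, and Gauss's lemma holds for polynomials over $\calO$.

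\begin{lemma}\label{lm:ode}
If $g\in\calO$ satisfies a nontrivial homogeneous linear differential equation over $K$, then $g$ is a polynomial in $L$.
\end{lemma}

\begin{proof}
Let $\sum_kp_k\,\partial^kg=0$, with $p_k\in\Bbbk[L]$ not all zero. Let $d$ be the largest of their degrees, and let $m$ be the least order of their coefficients at $L^d$. Denote by $e_k\in\CC$ the coefficient of $z^mL^d$ in $p_k$, so that $\chi(s):=\sum_ke_ks^k$ is a nonzero polynomial.

Take a large irrational $r$. Then $\nu_r(p_k-e_kz^mL^d)>m-rd$ for all $k$. The series $g$ has a unique monomial $z^sL^n$ of least valuation $\nu_r$. The operator $\partial_L$ strictly increases this valuation, so the coefficient of $z^{s+m}L^{n+d}$ in the equation gives $\chi(s)=0$. If $g$ is not a polynomial, then $n\to\infty$ as $r\to\infty$. Hence $s=\ord g_n\to\infty$, which is impossible for roots of $\chi$.
\end{proof}

Regard \eqref{eq:R} as an element of $\CC[L][[z]]$, and set
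\[
\hat f(z,L):=\frac{R(z,L)-R(z,L+2\pi\rmi)}{2\pi\rmi}\,.
\]
This is a convergent power series in $z$ and $z^2L$. By \eqref{eq:fR}, its value at $z=y-1$, $L=\log(1-y)-\rmi\pi$ is $f(y)$, for $y$ close to $1$.

\begin{lemma}\label{lm:irr}
The series $\hat f$ belongs to $\calM$ but not to $K$.
\end{lemma}

\begin{proof}
(i) \emph{Diagonal form.} The coefficient of $z^k$ in $\psi_{z,\xi}$ is a polynomial in $\xi$ of degree $k$. So there are formal power series $\phi_k(z)$, whose coefficients are $\psi_0$ times polynomials in $\bx$, such that
\[
\psi_{z,\xi}=\sum_{k\ge0}z^k\,\mathsf U_k(\xi)\,\phi_k(z).
\]
Here $2^k\phi_k(0)$ is the coefficient of $\lambda^k$ in
\[
\Psi_\lambda(\bx):=\exp\bigl\{x_1\sqrt{1+\lambda/2}+x_2\sqrt{1-\lambda/2}\bigr\}.
\]
Thus $\phi_k(0)/\psi_0$ is a polynomial of degree exactly $k$, and it is multiplied by $(-1)^k$ when $x_1$ and $x_2$ are exchanged. By \eqref{eq:Nb} and the orthogonality of the $\mathsf U_k$,
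\begin{equation}\label{eq:diag}
z^2L\,N=\sum_{k\ge0}d_k\,\phi_k\otimes\phi_k,\quad d_k:=\frac{z^{2k+2}L}{8\pi}\,,\qquad
b=\sum_{k\ge0}z^k\beta_k\,\phi_k,
\end{equation}
where $\beta_k\in\CC[[z]]$. For even $k$ we have $\beta_k(0)=\pi^{-2}\int_{-1}^1\mathsf U_k(\xi)(1-\xi^2)^{-1/2}\rmd\xi=1/\pi$.

\smallskip
(ii) \emph{Membership in $\calM$.} Let $R^{(n)}$ be obtained from \eqref{eq:R} by keeping only the terms $k\le n$ in \eqref{eq:diag}. Then $R^{(n)}\to R$ in the $z$-adic topology. Put $G:=(I-M(z))^{-1}$ and $\Gamma_{kl}:=\langle\phi_k,G\phi_l\rangle$. Inverting the finite-rank perturbation gives
\begin{equation}\label{eq:sys}
R^{(n)}=(Ga)(\bo)-\sum_{k\le n}u_k\,(G\phi_k)(\bo),\qquad
u_k+d_k\sum_{l\le n}\Gamma_{kl}\,u_l=Lz^k\tilde\beta_k\quad(0\le k\le n),
\end{equation}
where $\tilde\beta_k:=\beta_k+z^{k+2}\langle\phi_k,Ga\rangle/(8\pi)$.

By Cramer's rule, $R^{(n)}=\sigma^{(n)}/\tau^{(n)}$. Here $\tau^{(n)}:=\det(\delta_{kl}+d_k\Gamma_{kl})\equiv1\pmod z$, and $\sigma^{(n)}$ is the same determinant bordered by the column $(Lz^k\tilde\beta_k)$, the row $((G\phi_l)(\bo))$ and the corner entry $(Ga)(\bo)$. In both determinants, row $k$ is a unit row plus $Lz^k$ times a row over $\CC[[z]]$. Hence both converge $z$-adically, and their coefficients at $L^m$ have order at least $m(m-1)/2$, uniformly in $n$. So they converge in every valuation $\nu_r$ to elements of $\calO$. It follows that $R\in\calM$, and that $R^{(n)}\to R$ in every $\nu_r$. The shift $L\mapsto L+2\pi\rmi$ preserves $\calO$, so $\hat f\in\calM$.

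\smallskip
(iii) \emph{The $j$th scale.} The form $\langle\cdot,G_0\,\cdot\rangle$ is an inner product on real $L^2(D)$. Apply the Gram--Schmidt process in this inner product, without normalization, to the linearly independent functions $\phi_0(0),\phi_1(0),\dots$. Call the result $\varphi_0,\varphi_1,\dots$, and put
\[
\gamma_j:=\langle\varphi_j,G_0\varphi_j\rangle>0,\qquad h_j:=(G_0\varphi_j)(\bo).
\]
The function $\varphi_j$ has the same parity as $\phi_j(0)$ under the exchange of coordinates. Hence $h_j=0$ for odd $j$.

Fix an even $j$. The substitution $L=8\pi Xz^{-2j-2}$ defines an embedding $\iota_j:\calM\to\CC(X)((z))$, which carries $\nu_{2j+2}$ to the order in $z$. Take $n>j$ and write $\iota_ju_k=z^{-j-2}\,\hat u_k$. The system \eqref{eq:sys} becomes
\[
\hat u_k+Xz^{2(k-j)}(\Gamma\hat u)_k=8\pi Xz^{k-j}\tilde\beta_k .
\]
Divide the equations with $k<j$ by $Xz^{2(k-j)}$. All coefficients then lie in $\CC(X)[[z]]$, and at $z=0$ the system reads
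\[
(\Gamma\hat u)_k=0\quad(k<j),\qquad \hat u_j+X(\Gamma\hat u)_j=8X,\qquad \hat u_k=0\quad(k>j).
\]
It has the unique solution determined by $\sum_k\hat u_k\phi_k(0)=8X(1+\gamma_jX)^{-1}\varphi_j$. The system is therefore invertible over $\CC(X)[[z]]$. Its solution at $z=0$ does not depend on $n$, so letting $n\to\infty$ we obtain
\[
\iota_jR=-\frac{8h_jX}{1+\gamma_jX}\,z^{-j-2}+O(z^{-j-1}).
\]
The shift of $L$ by $2\pi\rmi$ is the shift of $X$ by $\rmi z^{2j+2}/4$. By Taylor's formula,
\begin{equation}\label{eq:scale}
\iota_j\hat f=\frac{h_j}{\pi(1+\gamma_jX)^2}\,z^j+O(z^{j+1}).
\end{equation}

\smallskip
(iv) \emph{Infinitely many $h_j$ are nonzero.} Otherwise $g:=\sum_jh_j\varphi_j/\gamma_j$ is a finite sum, and
\begin{equation}\label{eq:repr}
(G_0\varphi)(\bo)=\langle g,G_0\varphi\rangle
\end{equation}
for every $\varphi=\varphi_j$. Then \eqref{eq:repr} holds for all Taylor coefficients of $\Psi_\lambda$. By analytic continuation, it holds for $\varphi=\Psi_\lambda$ throughout the strip $|\Re\lambda|<2$.

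Now $(G_0\varphi)(\bo)=\varphi(\bo)+\langle k_0,\varphi\rangle$, where $k_0:=\sum_{n\ge1}S_0^n(\bo,\cdot)\in L^1(D)$. Hence
\[
1=\Psi_\lambda(\bo)=\langle G_0g-k_0,\Psi_\lambda\rangle,\qquad G_0g-k_0\in L^1(D).
\]
As $\lambda\to\rmi\infty$ along the imaginary axis, $|\Psi_\lambda|\le1$ and $\Psi_\lambda\to0$ on $D\setminus\{\bo\}$. This contradicts the dominated convergence theorem.

\smallskip
(v) \emph{Conclusion.} Suppose that $\hat f$ is a ratio of two polynomials in $L$ over $\Bbbk$. For large $j$, the term of lowest order in $z$ in the image of each polynomial under $\iota_j$ comes from its highest power of $L$ alone. The leading coefficient of $\iota_j\hat f$ is then a monomial in $X$. By (iv), this contradicts \eqref{eq:scale} for infinitely many $j$.
\end{proof}

Let $\Omega\supset\calM$ be an algebraically closed differential field with constants $\CC$. Call a differential field $E$ with $K\subset E\subset\Omega$ \emph{admissible} if it is linearly disjoint from $\calM$ over $K$ and has the following property, where $E\calM$ is the compositum.

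\smallskip
(P)\quad Let $X=(X_1,\dots,X_d)$ be indeterminates, and extend $\partial$ to $E\calM(X)$ by choosing arbitrary values $\partial X_k\in E(X)$. Suppose that $0\ne P\in E\calM[X]$ and that $\Lambda:=q\,\partial P/P$ belongs to $E\calM[X]$ for some $0\ne q\in E[X]$. Then $P$ is a scalar multiple of an element of $E[X]$.
\smallskip

The hypothesis in (P) is preserved if $P$ is multiplied by a nonzero scalar, or $q$ by a nonzero element of $E[X]$.

\begin{lemma}\label{lm:adm}
\textup{(a)} The field $K$ is admissible.

\textup{(b)} A finite extension of an admissible field is admissible.

\textup{(c)} Let $E$ be admissible, and let a matrix $Y$ over $\Omega$ satisfy $\partial Y=AY$, where $A$ has entries in $E$. If $E(Y)$ is purely transcendental over $E$, then it is admissible.
\end{lemma}

\begin{proof}
(a) We may assume that $q$ and all $q_k:=q\,\partial X_k$ lie in $\Bbbk[L][X]$, and that the coefficients of $P$ are coprime elements of $\calO$. Let $P^\partial$ be obtained by applying $\partial$ to the coefficients of $P$. Then
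\begin{equation}\label{eq:darboux}
qP^\partial+\sum_kq_k\,\frac{\partial P}{\partial X_k}=\Lambda P .
\end{equation}
By Gauss's lemma, $\Lambda\in\calO[X]$. Extend $\nu_r$ to $\calO[X]$ as the minimum over the coefficients; this is again a valuation. From \eqref{eq:darboux},
\[
\nu_r(\Lambda)\ge\min\bigl\{\nu_r(q),\,\min_k\nu_r(q_k)\bigr\}\ge-C(1+r)\qquad\text{for all }r>0 .
\]
So the coefficients of $\Lambda$ are polynomials in $L$.

Let $V\subset\calM$ be the $K$-span of the coefficients of $P$. By \eqref{eq:darboux}, $qP^\partial\in V[X]$. Multiplication by $q$ is injective on $(\calM/V)[X]$, so $P^\partial\in V[X]$. Thus the finite-dimensional space $V$ is stable under $\partial$, and every coefficient of $P$ satisfies a linear differential equation over $K$. By Lemma~\ref{lm:ode}, $P\in K[X]$.

\smallskip
(b) Let $E$ be admissible. If $a\in E\calM$ is algebraic over $E$, apply (P) with $\partial X=0$, $P=X-a$ and $q$ the minimal polynomial of $a$. This gives $a\in E$. So $E\calM/E$ is a regular extension. Consequently, any finite extension $E'$ of $E$ is linearly disjoint from $E\calM$ over $E$, and is algebraically closed in $E'\calM$. In particular, $E'$ is linearly disjoint from $\calM$ over $K$.

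Let $P,q,\Lambda$ be as in (P) for $E'$. Choose a basis $\omega_1=1,\omega_2,\dots$ of $E'$ over $E$, and put $X_k=\sum_l\omega_lZ_{kl}$ with new indeterminates $Z_{kl}$. The equations
\[
\sum_l\omega_l\,\partial Z_{kl}=\partial X_k-\sum_l(\partial\omega_l)\,Z_{kl}
\]
determine values $\partial Z_{kl}\in E(Z)$ compatible with the given derivation. Let $\mathrm{Nm}$ and $\mathrm{Tr}$ be the norm and trace from $E'\calM(Z)$ to $E\calM(Z)$. Then $\mathrm{Nm}\,q\in E[Z]$, and
\[
\mathrm{Nm}\,q\cdot\frac{\partial(\mathrm{Nm}\,P)}{\mathrm{Nm}\,P}=\mathrm{Tr}\Bigl(\Lambda\,\frac{\mathrm{Nm}\,q}{q}\Bigr)\in E\calM[Z].
\]
By (P) for $E$, the polynomial $\mathrm{Nm}\,P$ is proportional to one over $E$. Its factor $P$, scaled to have one coefficient equal to $1$, therefore has coefficients algebraic over $E$. These lie in $E'$.

\smallskip
(c) Let $X$ be a matrix of indeterminates with $\partial X=AX$. The space $V$ of polynomials in $X$ over $E$ of degree at most $n$ is stable under $\partial$. So is the subspace $J\subset E\calM\otimes_EV$ of the polynomials vanishing at $Y$. If $m:=\dim J>0$, then $\bigwedge^mJ$ is a $\partial$-stable line in $E\calM\otimes_E\bigwedge^mV$. Regard a basis of $\bigwedge^mV$ as a new set of indeterminates. A generator of this line is then a linear form to which (P) applies, with $q=1$. Hence the line is defined over $E$, and so is $J$. As $n$ is arbitrary, $E(Y)$ and $E\calM$ are linearly disjoint over $E$. It follows that $E(Y)$ and $\calM$ are linearly disjoint over $K$.

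Write $E(Y)=E(t)$, where $t$ is a tuple of algebraically independent elements. They remain independent over $E\calM$. Let $P,q,\Lambda$ be as in (P) for $E(t)$. We may assume that $P\in E\calM[t][X]$ has coprime coefficients in $E\calM[t]$, and that $q$, $q\,\partial t_l$ and $q\,\partial X_k$ all lie in $E[t,X]$. By Gauss's lemma, $\Lambda\in E\calM[t,X]$. Now (P) for $E$, with the indeterminates $(t,X)$, gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
We use the following facts. Over a differential field with constants $\CC$, every linear system has a Picard--Vessiot extension, that is, an extension generated by a fundamental matrix and having no new constants. It is unique up to isomorphism. If the base field is algebraically closed, this extension is obtained by base change from the function field of a connected linear algebraic group over $\CC$ \cite[\S\S1.3--1.4]{PS}. Such a group is a rational variety \cite[\S14]{Borel}, so the extension is then purely transcendental.

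Suppose that $f$ belongs to a tower \eqref{eq:tower} near some point of $(0,1)$. Equip these fields with the derivation $(y-1)\,\rmd/\rmd y$. Each $E_k/E_{k-1}$ is a Picard--Vessiot extension. Let $F\subset E_m$ be the differential field generated by $f$ over $\CC(y)$.

By Theorem~\ref{th2}, the algebraic differential relations satisfied by $f$ are the same on all subintervals of $(0,1)$. By the uniqueness of expansions in powers of $1-y$ and $\log(1-y)$, they are exactly the relations satisfied by $\hat f$, with $z=y-1$. In view of Lemma~\ref{lm:irr}, we may thus identify $F$ with a differential subfield of $\calM$, and $f$ with $\hat f$.

The extensions $FE_k/FE_{k-1}$ are also Picard--Vessiot. Adjoin to $\calM$, one after another, Picard--Vessiot extensions for the $m$ systems, and let $\Omega$ be the algebraic closure of the result. By uniqueness at each step, the embedding of $F$ in $\calM$ extends to an embedding of $E_m$ in $\Omega$.

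We claim that each $E_k$ lies in an admissible field. For $E_0$ take $K$, by Lemma~\ref{lm:adm}(a). Suppose that $E_{k-1}\subset E$ with $E$ admissible, and let $\bar E$ be the algebraic closure of $E$ in $\Omega$. Then $\bar E(Y_k)$ is purely transcendental over $\bar E$. Only finitely many elements of $\bar E$ are needed to express $Y_k$ and a pure transcendence basis in terms of each other. So $E'(Y_k)$ is purely transcendental over $E'$ for some finite extension $E'$ of $E$. By Lemma~\ref{lm:adm}(b) and (c), the field $E'(Y_k)\supset E_k$ is admissible.

Thus $\hat f$ lies in an admissible field, and also in $\calM$. By linear disjointness, $\hat f\in K$. This contradicts Lemma~\ref{lm:irr}, and Theorem~\ref{th4} is proved.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

Theorem~\ref{th4} covers the functions that can be reached by solving linear differential equations. It does not exclude a nonlinear algebraic differential equation for $f$, such as a Painlev\'e equation. We conjecture that $f$ satisfies no such equation. The expansion at $y=1$ seems unlikely to decide this by itself, because tau functions of Painlev\'e equations can also have infinitely many scales of the kind seen in \eqref{eq:scale}.

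Our results concern a single quadrant. For a general wedge, we expect that oblique coordinates lead to a recursion similar to \eqref{eq:rec}. The comparison of Section~\ref{sec:FK}, however, relies on the independence of the two coordinates, and hence on the right angle. For the pair of opposite quadrants considered in \cite{ES}, the last term of \eqref{eq:key} acquires a factor $2$, and the bound of Lemma~\ref{lm:comp} no longer gives a contraction at $z=0$. We expect Theorem~\ref{th4} to hold for that variant and for every wedge other than a half-plane, but we have not proved this.

\begin{thebibliography}{99}

\bibitem{BB} R.~F. Bass and K. Burdzy, \emph{Eigenvalue expansions for Brownian motion with an application to occupation times}, Electron. J. Probab. \textbf{1} (1996), no.~3, 1--19.

\bibitem{BD} N.~H. Bingham and R.~A. Doney, \emph{On higher-dimensional analogues of the arc-sine law}, J. Appl. Probab. \textbf{25} (1988), 120--131.

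\bibitem{BR} L. Bogachev and N. Ratanov, \emph{Occupation time distributions for the telegraph process}, arXiv:1007.3139 (2010).

\bibitem{Borel} A. Borel, \emph{Linear Algebraic Groups}, 2nd ed., Springer, New York, 1991.

\bibitem{Desbois} J. Desbois, \emph{Occupation times for planar and higher dimensional Brownian motion}, J. Phys. A \textbf{40} (2007), 2251--2262.

\bibitem{ES} P.~A. Ernst and L. Shepp, \emph{On occupation times of the first and third quadrants for planar Brownian motion}, J. Appl. Probab. \textbf{54} (2017); arXiv:1602.07605.

\bibitem{GGK} I. Gohberg, S. Goldberg and M.~A. Kaashoek, \emph{Classes of Linear Operators}, Vol.~I, Birkh\"auser, Basel, 1990.

\bibitem{KTG} A. Kumar, K. Thyagarajan and A.~K. Ghatak, \emph{Analysis of rectangular-core dielectric waveguides: an accurate perturbation approach}, Opt. Lett. \textbf{8} (1983), 63--65.

\bibitem{KS} P. Kumbhakar and V.~R. Srinivasan, \emph{Differential subfields of strongly normal extensions and algebraic differential equations}, arXiv:2507.16435 (2025).

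\bibitem{Laz} M. Lazard, \emph{Les z\'eros des fonctions analytiques d'une variable sur un corps valu\'e complet}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{14} (1962), 47--75.

\bibitem{Levy} P. L\'evy, \emph{Sur certains processus stochastiques homog\`enes}, Compositio Math. \textbf{7} (1939), 283--339.

\bibitem{MW} T. Meyre and W. Werner, \emph{On the occupation times of cones by Brownian motion}, Probab. Theory Related Fields \textbf{101} (1995), 409--419.

\bibitem{Nak} K. Nakayama, \emph{On the asymptotic behavior of the occupation time in cones of $d$-dimensional Brownian motion}, Proc. Japan Acad. Ser. A \textbf{73} (1997), 26--28.

\bibitem{Nish} K. Nishioka, \emph{A note on the transcendency of Painlev\'e's first transcendent}, Nagoya Math. J. \textbf{109} (1988), 63--67.

\bibitem{Prof} C. Profeta, \emph{A remark on positive sojourn times of symmetric processes}, J. Appl. Probab. \textbf{55} (2018).

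\bibitem{PS} M. van der Put and M.~F. Singer, \emph{Galois Theory of Linear Differential Equations}, Springer, Berlin, 2003.

\bibitem{Ume} H. Umemura, \emph{Second proof of the irreducibility of the first differential equation of Painlev\'e}, Nagoya Math. J. \textbf{117} (1990), 125--171.

\end{thebibliography}

\end{document}
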